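\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Mon}{\mathcal{N}}
\newcommand{\red}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Splitting Lie algebroids along a compact leaf]{Splitting Lie algebroids and Poisson structures along a compact leaf}
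\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near a point, a Lie algebroid is the product of the tangent algebroid of a leaf with a transverse algebroid. We prove a splitting theorem along an entire leaf. If the leaf is compact and has finite fundamental group, then near it the algebroid is associated to a principal bundle with compact structure group $K$ and to an inner action of $K$ on the transverse algebroid. Nothing is assumed about the isotropy or about integrability. The inner action is unique, so this classifies smooth germs along the leaf. For Poisson manifolds, every such germ is the minimal coupling of a unique Hamiltonian $K$-space. The loops in $K$ carry the spherical periods that obstruct integrability. When the homotopy bundle of the leaf is compact, these periods are complete invariants, and this removes the cohomological hypothesis from the normal form theorem of Crainic and M\u{a}rcu\c{t}.
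\end{abstract}

\maketitle

\section{Introduction}

The geometry of a Lie algebroid $A\to M$ is organized by its leaves. The main example is the cotangent algebroid of a Poisson manifold, whose leaves are the symplectic leaves. Near a single point of a leaf $L$ the picture is simple: by the splitting theorems (\cite{We83,Fe02}, see also \cite{BLM}), $A$ is the product of $TL$ with a \emph{transverse} algebroid. Along the whole of $L$ this product is twisted. The twisting contributes to the obstructions to integrability found by Crainic and Fernandes \cite{CF03}, which are attached to the $2$-spheres in the leaves.

These obstructions are hard to compute, in part because little is known about how $A$ can twist. For a $\mathcal{VB}$-algebroid the twisting is linear in the fibre directions and is described by connections and a $2$-form. Cabrera, Brahic and Ortiz \cite{CBO} proved that a $\mathcal{VB}$-algebroid over an integrable base is integrable exactly when the spherical periods of this form vanish. Their basic non-integrable example is the bundle $TS^2\oplus\R c$ over $S^2\times\R$, with $c$ central and
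\begin{equation}\label{eq:example}
[X,Y]_A=[X,Y]+e\,\omega(X,Y)\,c .
\end{equation}
Here $e$ is the coordinate on $\R$ and $\omega$ is an area form. Two questions arise once linearity is dropped. What does an \emph{arbitrary} Lie algebroid look like around a leaf? And are the periods only obstructions, or do they determine the algebroid?

The known smooth answers to the first question restrict either the leaf or the isotropy. When $L$ is a point, they are Conn's linearization theorem \cite{Conn} and the Levi decomposition of Monnier and Zung \cite{MZ}. Both were proved by the Nash--Moser method, and a geometric proof of the former is given in \cite{CF11}. Around a general symplectic leaf, Vorobjev \cite{Vo} described the Poisson structure by nonlinear coupling data and constructed its linear model. Crainic and M\u{a}rcu\c{t} \cite{CM} proved that it is isomorphic to this model if the homotopy bundle of the leaf is a compact manifold with vanishing second de Rham cohomology. M\u{a}rcu\c{t} \cite{Ma} extended this to a rigidity theorem around Poisson submanifolds, under similar hypotheses. For arbitrary isotropy there are formal results on singular foliations \cite{LGR,FLG}, and a splitting theorem for holomorphic Poisson structures on compact K\"ahler manifolds \cite{DPPT}.

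In this paper we answer the first question, in the smooth category, for \emph{every compact leaf with finite fundamental group}. These are the hypotheses of Reeb's stability theorem. The main result is Theorem \ref{thm:main}. From the restriction of $A$ to $L$ we construct a principal bundle $P\to L$ with compact structure group $K$. The theorem says that $K$ acts by inner automorphisms on the transverse algebroid $\A$, and that
\[
A\cong P\times_K\A\qquad\text{near } L .
\]
The inner action is unique up to isomorphism. Germs along $L$ are therefore classified by germs at a point with a compact symmetry group. The Poisson version is Theorem \ref{thm:poisson}: around a compact symplectic leaf with finite fundamental group, every Poisson structure is the minimal coupling, in the sense of Sternberg \cite{St}, of a unique germ of Hamiltonian $K$-space.

The second question can be answered from this. One has $\pi_1(K)\otimes\R\cong\pi_2(L)\otimes\R$, and the spherical periods are the values of the inner action on loops in $K$. Together with the transverse algebroid they determine the monodromy (Proposition \ref{prop:monodromy}). If the homotopy bundle of $L$ is compact, they are the only invariants beyond first order (Corollaries \ref{cor:periods} and \ref{cor:poissonperiods}). In the Poisson case the moduli space of germs is then an explicit vector space of invariant functions. It is zero under the hypotheses of \cite{CM} and \cite{Conn}, so both theorems are recovered.

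The proof uses neither the Nash--Moser method nor an integration of $A$. We look for a family of Lie algebroid morphisms $TP\to A$ parametrized by the normal space of $L$. Each member solves a Maurer--Cartan equation on the compact manifold $P$, and the normal variable enters only as a parameter. No derivatives are lost, so the inverse function theorem applies, and it gives a $K$-equivariant family. Two of the ingredients are borrowed. The reduction of a Maurer--Cartan equation to a linear one is due to Kuranishi \cite{Ku}, and it was applied to algebroid morphisms defined on simplices by \v{S}evera and \v{S}ira\v{n} \cite{SS}. The use of closed $2$-forms to make a transitive algebroid integrable appears in the work of Androulidakis and Antonini \cite{AA}.

Section \ref{sec:background} collects background material and describes the model $P\times_K\A$. In Section \ref{sec:splitting} we prove the splitting theorem and compute the periods. Section \ref{sec:poisson} treats Poisson structures.

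\section{Background material about leaves and inner actions}\label{sec:background}

Manifolds and maps are smooth, and statements made ``near'' a submanifold concern germs along it. Groups act on the left, their Lie algebras are defined by right-invariant vector fields, and $X_N$ denotes the vector field on $N$ generated by $X$.

\subsection{Leaves, flows and monodromy}
Let $A\to M$ be a Lie algebroid with anchor $\rho$, and let $L$ be a compact leaf. The restriction $A_L$ is a transitive Lie algebroid. It acts on the normal bundle $\nu$ of $L$ by the Bott representation, and the action algebroid $A_L\ltimes\nu$ is the \textbf{linear model} of $A$. We call $A$ \textbf{linearizable} if it is isomorphic to this model near $L$.

A time-dependent section $a_t$ of $A$ has a \textbf{flow} $\Phi_t$ by local automorphisms, defined by
\[
\tfrac{d}{dt}\,\Phi_{t*}b=-[a_t,\Phi_{t*}b],\qquad b\in\Gamma(A).
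\]
If $a_t$ vanishes along $L$, the flow is defined near $L$ for all $t\in[0,1]$ and is the identity on $A_L$.

We use th following facts from \cite{CF03}; see also \cite{Me}. Let $\Mon(A)$ be the set of $a\in\ker\rho$ whose constant path is $A$-homotopic to a zero path. Then $A$ is integrable if and only if no sequence of non-zero elements of $\Mon(A)$ converges to a point of the zero section.

For a transitive algebroid $A_L$ with isotropy algebra $\g$, there is a homomorphism $\partial:\pi_2(L)\to G(\g)$ to the simply connected group of $\g$. It is natural for morphisms over $L$, and $A_L$ is integrable if and only if its image is discrete. In that case $A_L$ is the Atiyah algebroid of a principal bundle $P_A\to L$ with simply connected total space, called the \textbf{homotopy bundle}.

Given a flat vector bundle $\h_L\to L$ and a closed form $\omega\in\Omega^2(L;\h_L)$, we write $A_L\oplus_\omega\h_L$ for the extension with bracket
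\[
[(a,s),(b,t)]=\bigl([a,b],\ \nabla_{\rho a}t-\nabla_{\rho b}s+\omega(\rho a,\rho b)\bigr).
\]
For $TL\oplus_\omega\h_L$, the element $\partial\gamma$ is, up to sign, the \textbf{spherical period} $\int_\gamma\omega$.

\subsection{Inner actions and associated algebroids}

\begin{definition}
An \textbf{inner action} of a Lie group $K$ on a Lie algebroid $B$ is an action by automorphisms together with an equivariant linear map $\eps:\kk\to\Gamma(B)$, such that the flow of $\eps(X)$ is the action of $\exp(tX)$. An \textbf{isomorphism} of inner actions is an equivariant isomorphism of Lie algebroids that intertwines the maps $\eps$.
\end{definition}

The flow of a $K$-invariant section commutes with $K$ and fixes every $\eps(X)$. It is thus an automorphism of the inner action.

If $f:N\to M$ is a principal $K$-bundle, the pull-back algebroid
\[
f^!A=\{(Y,a)\in TN\times A:\ df(Y)=\rho(a)\}
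\]
has an inner action, with $\eps(X)=(X_N,0)$. Conversely, let $B\to N$ have an inner action covering the principal one. The invariant sections of $B$ form a Lie algebra, in which those with values in the span of $\eps(\kk)$ form an ideal. Hence $B\red K:=(B/\eps(\kk))/K$ is a Lie algebroid over $M$. The two constructions are inverse to each other.

\begin{definition}
Let $K$ be compact. A \textbf{transverse model} is a germ at $0$ of a Lie algebroid $\A$ over a representation $V$ of $K$, with anchor vanishing at $0$, together with an inner action $j:\kk\to\Gamma(\A)$ covering the given action on $V$. Given a principal $K$-bundle $P\to L$, the \textbf{associated algebroid} is
\[
P\times_K\A:=(TP\times\A)\red K,\qquad \eps(X)=(X_P,j(X)).
\]
\end{definition}

Isomorphisms of transverse models are not required to be linear on $V$. The fibre $\g=\A_0$ is a Lie algebra with an inner action $j_0:\kk\to\g$. The algebroid $P\times_K\A$ is defined near the zero section $L$ of $P\times_KV$. This section is a leaf, and the restriction to it is $P\times_K\g$.

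\subsection{Flat connections}\label{sub:flat}
Let $L$ be a compact leaf of $A$, and let $q:P\to L$ be a principal $K$-bundle with $P$ compact and simply connected. Choose a retraction $\tau:U\to L$ of a small neighbourhood of $L$, and put
\[
N=U\times_LP,\qquad f:N\to U,\qquad B=f^!A .
\]
Then $P\subset N$ is a leaf of $B$, and $B_P=q^!A_L$. The anchor followed by the projection $N\to P$ is a Lie algebroid morphism $B\to TP$. It is surjective near $P$, and we denote its kernel by $\VV$. A \textbf{connection} on $B$ is a splitting of this morphism, which we regard as a map $\sigma:\mathfrak X(P)\to\Gamma(B)$. It is \textbf{flat} if it preserves brackets.

\begin{lemma}\label{lem:flat}
A $K$-invariant flat connection $\sigma$ determines a transverse model $\A$ and an isomorphism of inner actions $B\cong TP\times\A$ near $P$, which takes $\sigma$ to the inclusion of $TP$. In particular $A\cong P\times_K\A$ near $L$.
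\end{lemma}

\begin{proof}
The vector fields $\rho(\sigma Y)$ define a flat Ehresmann connection on $N\to P$ that has $P$ as a leaf. As $P$ is compact and simply connected, the nearby leaves are graphs of sections. So $N\cong P\times V$ near $P$, where $V$ is the leaf space. The group $K$ acts on $V$ with a fixed point, and by Bochner's theorem the action is linear in suitable coordinates.

The derivations $[\sigma Y,\cdot\,]$ define a flat connection on $\VV$ along these leaves. The parallel sections are closed under the bracket and are the sections of a Lie algebroid $\A\to V$, and $B=TP\times\A$. Since $\sigma$ is invariant, $K$ acts on both factors, and $[\eps(X),\sigma Y]=\sigma[X_P,Y]$. Therefore
\[
j(X):=\eps(X)-\sigma(X_P)
\]
is a parallel section of $\VV$. It has the same bracket as $\eps(X)$ with every parallel section, so it makes the action on $\A$ inner.
\end{proof}

As a Lie algebroid, $\A$ is the restriction of $\VV$ to a fibre of $N\to P$. It is thus the transverse algebroid of $A$, on a fibre of $\tau$.

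\section{Splitting of Lie algebroids}\label{sec:splitting}

In this section we construct the flat connection required by Lemma \ref{lem:flat}. We first do so over the leaf, and then extend it to a neighbourhood.

\subsection{Compact frames}

\begin{definition}
Let $A_L$ be a transitive Lie algebroid over a compact connected manifold $L$. A \textbf{compact frame} for $A_L$ consists of:
\begin{itemize}
\item a principal bundle $q:P\to L$ with compact structure group $K$, such that $P$ is simply connected and $H^2(P;\R)=0$;
\item a $K$-invariant Lie algebroid morphism $\theta:TP\to A_L$ covering $q$.
\end{itemize}
\end{definition}

Giving $\theta$ is the same as giving an invariant flat connection $\sigma_0(Y)=(Y,\theta Y)$ on $q^!A_L$. By Lemma \ref{lem:flat} applied to $A_L$, a frame gives the isotropy algebra $\g$ an inner action $j_0$, and identifies $A_L$ with $P\times_K\g$. The homotopy sequence of $q$ gives
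\begin{equation}\label{eq:homotopy}
\pi_0(K)\cong\pi_1(L),\qquad \pi_1(K)\otimes\R\cong\pi_2(L)\otimes\R .
\end{equation}

\begin{proposition}\label{prop:frame}
If $\pi_1(L)$ is finite, then $A_L$ has a compact frame in which $\ker j_0$ is central in $\kk$.
\end{proposition}

\begin{proof}
The universal cover $\tilde L$ is compact, so $\pi_2(L)$ is finitely generated. Put $\h=\pi_2(L)\otimes\R$, and let $\h_L$ be the flat bundle defined by the action of $\pi_1(L)$ on $\h$. We have $H^2(\tilde L;\h)=\Hom(\pi_2(L),\h)$. Averaging over $\pi_1(L)$, we find a closed form $\omega\in\Omega^2(L;\h_L)$ with $\int_\gamma\omega=\gamma$ for all $\gamma\in\pi_2(L)$.

Let $A'=A_L\oplus_\omega\h_L$. By naturality, the second component of its homomorphism $\partial:\pi_2(L)\to G(\g)\times\h$ is $\gamma\mapsto\pm\gamma$. This component has finite kernel and discrete image. So $\partial$ has discrete image and $A'$ is integrable.

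Let $P'\to L$ be the homotopy bundle of $A'$, with structure group $H$. The form $\rho^*\omega$ on $A'$ is, up to sign, the differential of the projection $A'\to\h_L$. Hence $\omega$ pulls back to an exact form on $P'$, and the image of $\pi_2(P')$ in $\pi_2(L)$ is torsion. Since $\pi_2(H)=0$, the map $\pi_2(P')\to\pi_2(L)$ is injective. It follows that $H^2(P';\R)=0$.

The group $H$ has finitely many components, because $\pi_0(H)\cong\pi_1(L)$. It therefore has a maximal compact subgroup $K$, and $H/K$ is contractible \cite[Ch.~XV]{Ho}. So $P'$ has a reduction $P\subset P'$ to $K$, and the inclusion is a homotopy equivalence. Let $\theta$ be the composition $TP\subset TP'\to A'\to A_L$. Then $j_0$ is the restriction to $\kk$ of the projection $\g\oplus\h\to\g$, whose kernel is central.
\end{proof}

\subsection{Extending the flat connection}
Fix a compact leaf $L$ of $A$ and a compact frame for $A_L$. We keep the notation of Section \ref{sub:flat}. The next result is the main step of the paper.

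\begin{proposition}\label{prop:key}
Near $P$, the algebroid $B$ has a $K$-invariant flat connection that extends $\sigma_0$. Any two such connections are related by the flow of a $K$-invariant time-dependent section of $\VV$ that vanishes along $P$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Through $\sigma_0$, the Bott representation and the bracket induce invariant flat connections on the normal bundle of $P$ in $N$ and on $\VV|_P$. As $P$ is simply connected, they trivialize these bundles as $P\times V$ and $P\times\g$, where $V$ and $\g$ are representations of $K$. A tubular neighbourhood of $L$ with projection $\tau$ then identifies $N$ equivariantly with a neighbourhood of $P\times\{0\}$ in $P\times V$.

Extend the decomposition $B_P=\sigma_0(TP)\oplus(P\times\g)$ to an equivariant isomorphism of vector bundles $B\cong TP\oplus\g$, in which $B\to TP$ is the first projection. This is possible by averaging over $K$. A form on $B$ is now a form on $P$ that depends smoothly on $v\in V$ and polynomially on odd coordinates $\xi$ on $\g$. On $\Omega(P)$ the differential $d_B$ is the de Rham differential, and
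\begin{equation}\label{eq:dB}
\begin{aligned}
d_Bv&=\Gamma_1(v)+\Gamma_0(v)\,\xi,\\
d_B\xi&=R_2(v)+R_1(v)\,\xi+R_0(v)(\xi,\xi).
\end{aligned}
\end{equation}
The coefficients are forms on $P$, of the degree shown by their subscript. They satisfy
\begin{equation}\label{eq:vanish}
\Gamma_1(0)=0,\quad \Gamma_0(0)=0,\quad R_2(0)=0,\quad \partial_v\Gamma_1(0)=0,\quad R_1(0)=0 .
\end{equation}
The first two equations say that $P$ is a leaf, and the third that $\sigma_0$ is flat. The last two say that our trivializations are parallel.

\emph{Step 2: the Maurer--Cartan equation.} A pair
\[
w=(u,\alpha)\in\Omega^0(P;V)\oplus\Omega^1(P;\g),
\]
with $u$ small, defines a bundle map $\sigma_w:TP\to B$, $Y\mapsto(Y,\alpha(Y))$, covering $p\mapsto(p,u(p))$. Let $C(w)$ be the result of substituting $(u,\alpha)$ for $(v,\xi)$ in the right-hand sides of \eqref{eq:dB}, and put
\[
E(w)=dw-C(w)\ \in\ \Omega^1(P;V)\oplus\Omega^2(P;\g).
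\]
The operator $\mathcal E=d\,\sigma_w^*-\sigma_w^*\,d_B$ is a derivation along $\sigma_w^*$. It vanishes on $\Omega(P)$, and its values on $v$ and $\xi$ are the two components of $E(w)$. So $\sigma_w$ is a Lie algebroid morphism if and only if $E(w)=0$.

Since $d_B^2=0$, we have $d\,\mathcal E=-\mathcal E\,d_B$. Applying this to $v$ and $\xi$ gives the Bianchi identity
\begin{equation}\label{eq:bianchi}
dE(w)=\ell(w)E(w).
\end{equation}
Here $\ell(w)$ is a bundle map whose entries are, up to sign, the partial derivatives of the right-hand sides of \eqref{eq:dB} with respect to $v$ and $\xi$, evaluated at $w$.

By \eqref{eq:vanish} we have $C(0)=0$, and the only one of these derivatives that survives at $w=0$ is $\partial_vR_2(0)$. Thus $DC(0)$ and $\ell(0)$ are \emph{strictly triangular}: they take $V$-valued forms to $\g$-valued forms and annihilate $\g$-valued forms.

\emph{Step 3: solving the equation.} Choose a $K$-invariant metric on $P$, and let $h$ be the composition of the codifferential with the Green operator. It commutes with $K$, it maps the Sobolev space $W^{k,2}$ to $W^{k+1,2}$, and the functions in its image have mean zero. Since $H^1(P;\R)=H^2(P;\R)=0$, we have $dh+hd=1$ on forms of degree $1$ and $2$.

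Fix $k>\frac12\dim P$ and define
\[
\kappa(w)=w-h\,C(w).
\]
This is a smooth equivariant map on a neighbourhood of $0$ in the $W^{k,2}$-completion. Its derivative $1-h\,DC(0)$ at $0$ is unipotent, so $\kappa$ is a diffeomorphism near $0$. Moreover $C$ is smooth on every $W^{m,2}$ with $m\geq k$, and $h$ gains a derivative. By induction on $m$ in the identity $w=\kappa(w)+hC(w)$, we see that $w$ is a smooth form if $\kappa(w)$ is. The same induction shows that $w$ is a smooth family of smooth forms if $\kappa(w)$ is.

For smooth $w$ we have $dC(w)=-dE(w)$, so \eqref{eq:bianchi} gives
\[
d\kappa(w)=dw-C(w)+h\,dC(w)=\bigl(1-h\,\ell(w)\bigr)E(w).
\]
The operator $1-h\,\ell(0)$ on $L^2$ is unipotent, so $1-h\,\ell(w)$ is invertible when $w$ is $C^0$-small. We conclude that, for small $w$,
\begin{equation}\label{eq:kuranishi}
\sigma_w\ \text{is a Lie algebroid morphism}\iff d\kappa(w)=0 .
\end{equation}

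\emph{Step 4: existence.} Let $\mathcal Z$ be the vector space of germs at $0$ of smooth equivariant maps $\zeta$ from $V$ to the closed forms in $\Omega^1(P;\g)$, with $\zeta(0)=0$. Given $\zeta\in\mathcal Z$, regard $v\in V$ as a constant function on $P$ and set
\[
w_v=(u_v,\alpha_v)=\kappa^{-1}(v,\zeta(v)).
\]
This family is smooth and equivariant, and $w_0=0$. By \eqref{eq:kuranishi}, each $\sigma_{w_v}$ is a Lie algebroid morphism.

Since $DC(0)$ is strictly triangular, $u_v=v+O(|v|^2)$. So $(p,v)\mapsto(p,u_v(p))$ is an equivariant diffeomorphism near $P\times\{0\}$. The morphisms $\sigma_{w_v}$ therefore fit together into an invariant flat connection $\sigma^\zeta$ that extends $\sigma_0$. Taking $\zeta=0$ proves existence.

\emph{Step 5: uniqueness.} Let $\sigma$ be any invariant flat connection that extends $\sigma_0$. Along each leaf of $\rho\circ\sigma$ near $P$ it is a morphism $\sigma_w$ with $w=(u,\alpha)$ small. By \eqref{eq:kuranishi} we have $\kappa(w)=(v,\zeta)$ with $v$ constant and $\zeta$ closed, and $v$ is the mean value of $u$. By \eqref{eq:vanish} the leaves satisfy $du=O(|u|^2)$, so the mean value is an equivariant coordinate on the leaf space. Hence $\sigma=\sigma^\zeta$ for some $\zeta\in\mathcal Z$.

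Two such connections $\sigma^{(0)}$ and $\sigma^{(1)}$ are thus joined by a smooth path $\sigma^{(t)}$ of such connections, coming from a segment in $\mathcal Z$. The derivative $\dot\sigma^{(t)}$ takes values in $\VV$ and vanishes along $P$. Differentiating the flatness equation gives
\[
[\sigma^{(t)}Y,\dot\sigma^{(t)}Y']-[\sigma^{(t)}Y',\dot\sigma^{(t)}Y]=\dot\sigma^{(t)}[Y,Y'] .
\]
Trivialize $\VV$ along the leaves of $\sigma^{(t)}$, as in Lemma \ref{lem:flat}. The last equation says that $\dot\sigma^{(t)}$ is, on each leaf, a closed vector-valued $1$-form on $P$.

Applying $h$ leaf by leaf, we obtain a section $a_t=h\dot\sigma^{(t)}$ of $\VV$. It is smooth in $t$, invariant, and zero along $P$, and it satisfies
\[
\dot\sigma^{(t)}Y=[\sigma^{(t)}Y,a_t]=-[a_t,\sigma^{(t)}Y].
\]
So the flow of $a_t$ takes $\sigma^{(0)}$ to $\sigma^{(t)}$.
\end{proof}

\subsection{The splitting theorem}

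\begin{theorem}\label{thm:main}
Let $L$ be a compact leaf with finite fundamental group of a Lie algebroid $A$. Then $A_L$ has a compact frame. Fix one, so that $A_L=P\times_K\g$.
\begin{enumerate}[(i)]
\item There are a transverse model $\A$, with $\A_0=\g$ as inner actions, and an isomorphism
\[
A\cong P\times_K\A\qquad\text{near } L
\]
that is the identity on $A_L$.
\item The model $\A$ is unique, up to an isomorphism of inner actions that is the identity on $\g$.
\end{enumerate}
\end{theorem}

\begin{proof}
A frame exists by Proposition \ref{prop:frame}. Part (i) follows from Proposition \ref{prop:key} and Lemma \ref{lem:flat}.

An isomorphism as in (i) determines a retraction $\tau$ and an invariant flat connection $\sigma$ extending $\sigma_0$, and Lemma \ref{lem:flat} recovers $\A$ from these. To prove (ii), we show that the model given by the lemma does not depend on $(\tau,\sigma)$.

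Two retractions are joined, near $L$, by a smooth path of retractions $\tau_t$. The maps $d\tau_t\circ\rho:A\to TL$ are surjective near $L$, and $\partial_t\tau_t$ vanishes on $L$. So there is a time-dependent section $a_t$ of $A$, vanishing along $L$, with $d\tau_t(\rho a_t)=-\partial_t\tau_t$. Its flow is the identity on $A_L$ and carries $\tau_0$ to $\tau_1$. It lifts to an isomorphism between the corresponding algebroids $B$, compatible with the inner actions and with the projections to $TP$. We may therefore assume that the retractions agree.

The two connections are then related by the flow in Proposition \ref{prop:key}. This flow is an automorphism of the inner action on $B$, it preserves the projection to $TP$, and it is the identity on $B_P$. It induces the required isomorphism of models.
\end{proof}

The frame depends only on $A_L$, and every model with $\A_0=\g$ arises from some $A$. So the theorem is a bijection between isomorphism classes of germs along $L$ with restriction $A_L$ and isomorphism classes of transverse models with fibre $\g$.

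\begin{example}[Products]
Let $L$ be compact and simply connected, with $H^2(L;\R)=0$. If the anchor of $A_L$ has a splitting that preserves brackets, this splitting is a frame with $K$ trivial. Then $A\cong TL\times\A$ near $L$. Such a splitting always exists when $\g$ is solvable. Indeed, in the frame of Proposition \ref{prop:frame} the algebra $\kk$ is then abelian, so $K$ is trivial by \eqref{eq:homotopy}. For $\g=0$ this is Reeb stability for such leaves.
\end{example}

\begin{example}[Fixed points]
If $L$ is a point, the frame of Proposition \ref{prop:frame} is a maximal compact subgroup $P=K$ of $G(\g)$. The theorem extends its action on $\g$ to an inner action on the germ of $A$. When $\g$ has a compact Levi factor, this is the Levi decomposition of \cite{MZ}.
\end{example}

\subsection{Computing the periods}
Let $A=P\times_K\A$, with $P$ simply connected and $\A$ defined over an invariant ball in $V$. Fix $p_0\in P$. The isotropy algebra of $A$ at $[p_0,v]$ is the isotropy algebra of $\A$ at $v$.

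Let $k(t)$ be a loop in $K$ based at the identity, with $\dot kk^{-1}=X(t)$. The \textbf{period} of $j$ along $k$ at $v$ is the $\A$-path
\[
t\longmapsto j(X(t))\bigl(k(t)v\bigr).
\]
By \eqref{eq:homotopy}, the loops in $K$ correspond rationally to the spheres in $L$.

\begin{proposition}\label{prop:monodromy}
An element $a$ of the isotropy algebra at $[p_0,v]$ lies in $\Mon(A)$ if and only if its constant path is $\A$-homotopic to a period of $j$ at $v$.
\end{proposition}

\begin{proof}
Put $B=TP\times\A=f^!A$ and $n=(p_0,v)$. For a loop $k$, the $B$-path $\eps(X(t))(k(t)n)$ projects to the zero path in $A$. Its two components are a loop in $P$, which is contractible, and the period along $k$. So if $a$ is $\A$-homotopic to this period, it is $B$-homotopic to this path, and hence $a\in\Mon(A)$.

Conversely, take an $A$-homotopy from $a$ to the zero path. Lift its base map to $P\times V$, so that the lift equals $n$ on the three sides of the square other than the zero path. This gives a $B$-homotopy from $a$ to a path $\eps(X(t))(k(t)n)$, for some loop $k$. Now project to $\A$.
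\end{proof}

\begin{example}[The $\mathcal{VB}$-algebroid of \cite{CBO}]
For the algebroid \eqref{eq:example} and the leaf $S^2\times\{0\}$, the frame is the Hopf fibration $S^3\to S^2$. The model $\A$ is the trivial line bundle over $\R$, with zero bracket and trivial action of $K=S^1$. If $\lambda$ generates the kernel of $\exp$, then $j(\lambda)=\pm\bigl(\int_{S^2}\omega\bigr)e\,c$. These periods are non-zero for $e\neq0$ and tend to zero with $e$. This is the obstruction found in \cite{CBO}.
\end{example}

We now describe a case in which the periods are the only invariants. We say that $L$ is of \textbf{compact type} if $j_0:\kk\to\g$ is surjective for a frame as in Proposition \ref{prop:frame}. In that case we put $\ft=\ker j_0$ and identify $\g$ with an invariant complement, so that $\kk=\g\oplus\ft$.

\begin{lemma}\label{lem:compact}
Suppose that $A_L$ is integrable and that its homotopy bundle $P_A$ is compact. Then $L$ is of compact type, $\exp(\ft)$ is a torus, and $\dim\ft=\dim H^2(P_A;\R)$.
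\end{lemma}

\begin{proof}
Let $K_A$ be the structure group of $P_A$. It is compact, so $\pi_1(L)\cong\pi_0(K_A)$ is finite. In the notation of Proposition \ref{prop:frame}, the projection $A'\to A_L$ integrates to a map $P'\to P_A$, equivariant along a surjection $H\to K_A$. The kernel of this surjection is connected, because $P_A$ is simply connected. Hence the maximal compact subgroup $K$ maps onto $K_A$ \cite[Ch.~XV]{Ho}.

So $j_0$ is surjective, and $P\to P_A$ is a principal bundle whose group $T$ is compact with Lie algebra $\ft$. The group $T$ is connected, again because $P_A$ is simply connected, so it is a torus. Finally, $\pi_2(P_A)\otimes\R\cong\pi_1(T)\otimes\R$.
\end{proof}

Let $L$ be of compact type, and let $V$ be a representation of $K$ on which $\ft$ acts trivially. A \textbf{period map} is a germ at $0$ of a smooth equivariant map
\[
\varpi:V\to\Hom(\ft,\g),\qquad \varpi(0)=0,\qquad \bigl(\varpi(v)s\bigr)\cdot v=0\quad\text{for } s\in\ft .
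\]
The elements $s-\varpi(v)s$ form an invariant subbundle of the action algebroid $\kk\ltimes V$ on which the anchor vanishes. This subbundle is therefore an ideal. The quotient $\A_\varpi$ is a transverse model, with $j$ given by the projection.

\begin{corollary}\label{cor:periods}
Let $L$ be a leaf of compact type of $A$, with normal space $V$.
\begin{enumerate}[(i)]
\item Near $L$, the algebroid $A$ is isomorphic to $P\times_K\A_\varpi$ for some period map $\varpi$.
\item Two period maps give algebroids that are isomorphic, by an isomorphism equal to the identity on $A_L$, if and only if they differ by a germ of equivariant diffeomorphism of $(V,0)$.
\item $A$ is linearizable if and only if $\varpi=0$. If $A_L$ has a compact homotopy bundle, this is also equivalent to the integrability of $A$ near $L$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\A$ be the model of Theorem \ref{thm:main}. The action of $\kk$ on $V$ is the Bott representation composed with $j_0$, so $\ft$ acts trivially. Near $0$ the map $j$ trivializes $\A$ by $\g$. So there is a unique $\varpi$ with $j(s)(v)=j(\varpi(v)s)(v)$ for $s\in\ft$. It is equivariant and vanishes at $0$, and applying the anchor shows that it is a period map. Thus $\A=\A_\varpi$, which proves (i).

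An isomorphism of models intertwines the surjections $j$. It is therefore the same as an equivariant diffeomorphism of $V$ that matches their kernels. With Theorem \ref{thm:main}(ii), this proves (ii).

The period map $\varpi=0$ gives the linear model. Any linearization can be made the identity on $A_L$ by composing it with its inverse linear part. So the first claim of (iii) follows from (ii).

Suppose finally that $P_A$ is compact. The linear model is integrable, being the action algebroid of a representation of an integrable algebroid. Conversely, the elements $\lambda\in\ft$ with $\exp\lambda=1$ span $\ft$, by Lemma \ref{lem:compact}. The period along the loop $\exp(t\lambda)$ is the constant path $\varpi(v)\lambda$. It lies in $\Mon(A)$ by Proposition \ref{prop:monodromy}, and it tends to zero with $v$. If $A$ is integrable near $L$, it must vanish for all small $v$.
\end{proof}

\section{Splitting of Poisson structures}\label{sec:poisson}

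In this section we apply the previous results to the cotangent algebroid of a Poisson manifold.

\subsection{Dirac structures and minimal coupling}
We identify the cotangent algebroid of a Poisson structure $\pi$ with the Dirac structure $\Gr\pi=\{(\pi^\sharp\alpha,\alpha)\}\subset TM\oplus T^*M$. The form $\omega_S$ on a leaf $S$ is the one given by $\omega_S(Y,Y')=\alpha(Y')$ for $(Y,\alpha)\in\Gr\pi$.

A closed $2$-form $\Omega$ acts by the \textbf{gauge transformation} $e^\Omega(Y,\alpha)=(Y,\alpha+i_Y\Omega)$. It takes Dirac structures to Dirac structures and is an isomorphism of the underlying Lie algebroids. The flow of a section of a Dirac structure extends to $TM\oplus T^*M$, as the flow for the Dorfman bracket. This extension is a diffeomorphism followed by an exact gauge transformation. For a submersion $f$, the algebroid $f^!\Gr\pi$ is the pull-back Dirac structure. These facts can be found in \cite{BLM}.

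We need Moser's argument in the following form.

\begin{lemma}\label{lem:moser}
Let $S$ be a compact leaf of $\pi$, and let $\eta$ be a $1$-form that vanishes at the points of $S$. Then $e^{d\eta}\Gr\pi=\Gr\pi'$ near $S$, for a Poisson structure $\pi'$. There is a germ of Poisson diffeomorphism $\varphi$ from $\pi$ to $\pi'$ such that $e^{-d\eta}\circ\varphi_*$ is the flow of a time-dependent section of $\Gr\pi$ vanishing along $S$. If a group preserves $\pi$ and $\eta$, it preserves $\varphi$ and this section.
\end{lemma}

\begin{proof}
As $d\eta$ pulls back to zero on $S$, we have $e^{t\,d\eta}\Gr\pi=\Gr\pi_t$ near $S$ for $t\in[0,1]$. Let $\varphi_t$ be the flow of $Y_t=-\pi_t^\sharp\eta$. Differentiating in $t$ shows that $e^{-t\,d\eta}\circ\varphi_{t*}$ is the flow of $e^{-t\,d\eta}(Y_t,-\eta)$. This is a section of $\Gr\pi$, so its flow preserves $\Gr\pi$. Take $\varphi=\varphi_1$.
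\end{proof}

\begin{definition}
A \textbf{Hamiltonian model} is a germ of invariant Poisson structure $\pi_V$ on a representation $V$ of $K$, together with a germ of equivariant map $J:V\to\kk^*$, such that $\pi_V(0)=0$, $J(0)=0$ and $\pi_V^\sharp\,dJ_X=X_V$ for all $X\in\kk$.
\end{definition}

The cotangent algebroid $T^*V$ is then a transverse model, with $j(X)=dJ_X$.

Let $(S,\omega_S)$ be a compact symplectic manifold, and let $q:P\to S$ be a principal $K$-bundle with a connection form $\vartheta$. On $P\times V$ consider the Dirac structure
\begin{equation}\label{eq:coupling}
e^{\Omega_J}(TP\times\Gr\pi_V),\qquad \Omega_J=q^*\omega_S+d\langle J,\vartheta\rangle .
\end{equation}
It is invariant. It contains the sections $(X_{P\times V},0)$, because $i_{X_{P\times V}}\Omega_J=-dJ_X$. It is therefore the pull-back of a Dirac structure on $P\times_KV$.

The latter has $(S,\omega_S)$ as a leaf, and it is Poisson near $S$ since $\omega_S$ is non-degenerate. We call it the \textbf{minimal coupling} of the model (see \cite{St,Vo,BF}). The map $e^{\Omega_J}$ identifies its cotangent algebroid with $P\times_KT^*V$.

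\subsection{The splitting theorem for Poisson structures}

\begin{theorem}\label{thm:poisson}
Let $(S,\omega_S)$ be a compact symplectic leaf with finite fundamental group of a Poisson manifold $(M,\pi)$. Fix a compact frame for $A_S=T^*M|_S$, so that $A_S=P\times_K\g$, and a connection form $\vartheta$ on $P$.
\begin{enumerate}[(i)]
\item There is a Hamiltonian model $(V,\pi_V,J)$, with $T_0^*V=\g$ as inner actions, whose minimal coupling is Poisson diffeomorphic to $(M,\pi)$ near $S$. The diffeomorphism induces the identity on $A_S$.
\item The model is unique, up to an equivariant Poisson diffeomorphism that intertwines the maps $J$ and induces the identity on $\g$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $B=f^!\Gr\pi$, and let $\sigma$ be a connection given by Proposition \ref{prop:key}. Identify $N$ with $P\times V$ as in Lemma \ref{lem:flat}. Then $\sigma(Y)=(Y,\lambda(Y))$ for $Y\in TP$, where $\lambda(Y)$ is a covector on $P\times V$. We bigrade the forms on $P\times V$ and write $d=d_P+d_V$.

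Since $B$ is isotropic, there is a unique invariant $2$-form $\Omega'=\Omega^{2,0}+\Omega^{1,1}$ with $\lambda(Y)=i_Y\Omega'$. The flatness of $\sigma$ says that $i_{Y'}i_Yd\Omega'=0$ for $Y,Y'\in TP$, that is,
\[
d_P\Omega^{2,0}=0,\qquad d_V\Omega^{2,0}+d_P\Omega^{1,1}=0 .
\]
Applying $h$ in the variable of $P$, we find an invariant form $\beta^{1,0}$ with $d_P\beta^{1,0}=\Omega^{2,0}$. The form $\Omega^{1,1}-d_V\beta^{1,0}$ is then $d_P$-closed, so it equals $d_P\beta^{0,1}$ for an invariant form $\beta^{0,1}$. Put $\beta=\beta^{1,0}+\beta^{0,1}$. Then $\lambda(Y)=i_Yd\beta$ for all $Y\in TP$.

The Dirac structure $e^{-d\beta}B$ contains $TP$, so it is the product of $TP$ with an invariant Dirac structure on $V$. As $P\times\{0\}$ is a leaf, the latter is the graph of a Poisson structure $\pi_V$ near $0$, with $\pi_V(0)=0$. Thus
\begin{equation}\label{eq:B}
B=e^{d\beta}(TP\times\Gr\pi_V).
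\end{equation}
This is the decomposition of Lemma \ref{lem:flat}.

Let $J'_X=\beta(X_{P\times V})$. By invariance of $\beta$, the map $e^{-d\beta}$ takes the section $(X_{P\times V},0)$ of $B$ to $(X_{P\times V},dJ'_X)$. By \eqref{eq:B}, the function $J'_X$ depends only on $v$, and $\pi_V^\sharp\,dJ'_X=X_V$. The map $J'$ is equivariant, hence so is $J=J'-J'(0)$. So $(V,\pi_V,J)$ is a Hamiltonian model, and $T^*V$ is the transverse model of Theorem \ref{thm:main}.

It remains to replace $d\beta$ by $\Omega_J$. Let $\beta_0$ be the restriction of $\beta$ to $P\times\{0\}$, pulled back to $P\times V$. Computing the form on the leaf $P\times\{0\}$ of $B$ in two ways gives $d\beta_0=q^*\omega_S$. The $1$-form $\beta-\beta_0-\langle J,\vartheta\rangle$ is invariant and vanishes on the orbits of $K$. It therefore equals $f^*\eta$ for a $1$-form $\eta$ defined near $S$, and
\[
d\beta=\Omega_J+f^*d\eta .
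\]
The form $\eta$ pulls back to zero on $S$. After subtracting the differential of a function vanishing on $S$, we may assume that $\eta$ vanishes at the points of $S$.

By \eqref{eq:coupling} and \eqref{eq:B}, $\pi$ is the gauge transform of the minimal coupling by $d\eta$. Lemma \ref{lem:moser} gives the Poisson diffeomorphism. It induces the same map on $A_S$ as $e^{d\eta}$, which is the identity under our identifications.

(ii) Call a triple $(\tau,\sigma,\Omega)$ \emph{admissible} if $\tau$ is a retraction, $\sigma$ is an invariant flat connection extending $\sigma_0$, and $\Omega$ is an invariant closed $2$-form on $N$ such that $e^{-\Omega}\sigma$ takes values in $TN$. As in (i), such a triple determines a Hamiltonian model by the conditions
\[
e^{-\Omega}B=TP\times\Gr\pi_V,\qquad j(X)=dJ_X,\qquad J(0)=0 .
\]
A diffeomorphism as in (i) provides an admissible triple, with $\Omega=\Omega_J$, that returns the given model. So it suffices to show that all admissible triples give isomorphic models.

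In the proof of Theorem \ref{thm:main}, any two pairs $(\tau,\sigma)$ were related by flows of sections. On $B$, each of these flows acts as an equivariant diffeomorphism followed by a gauge transformation by an invariant closed form. It therefore takes admissible triples to admissible triples. It induces an isomorphism of the Hamiltonian models, and this is the identity on $\g$. So we may assume that the two triples differ only in $\Omega$.

The difference of the two forms is closed, invariant, and annihilated by $TP$. It is therefore the pull-back of $d\eta$, for an invariant $1$-form $\eta$ on $V$ with $\eta(0)=0$. The two Poisson structures on $V$, and their sections $j(X)$, are related by $e^{d\eta}$. Apply Lemma \ref{lem:moser} to the leaf $\{0\}$. The flow of an invariant section fixes each $j(X)$, so $\varphi$ intertwines the sections $dJ_X$. Since $J(0)=0$, it intertwines the maps $J$. It also induces the identity on $\g$.
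\end{proof}

\begin{example}[Solvable isotropy]
Let $S$ be compact and simply connected, and let $\g$ be solvable. This holds, for instance, if the transverse Poisson structure has zero linear part. In the frame of Proposition \ref{prop:frame}, $K$ is then a torus of dimension $\dim H^2(S;\R)$. So Poisson germs along $S$ are classified by Hamiltonian actions of this torus on the transverse Poisson structure. If the action is trivial, the components of $J$ are Casimir functions. The neighbourhood is then $S\times V$, and $J$ records the variation of the class of the symplectic form on $S\times\{v\}$.
\end{example}

\subsection{Periods as moduli}
Suppose that $S$ is of compact type, so that $\kk^*=\g^*\oplus\ft^*$. Let $\mathcal F$ be the vector space of germs of smooth equivariant maps
\[
F:\g^*\to\ft^*,\qquad F(0)=0,\qquad dF(0)=0 .
\]
The graph of $F$ is an invariant submanifold of $\kk^*$, hence a Poisson submanifold for the linear Poisson structure. It is a Hamiltonian model, with $J$ the inclusion. We denote its minimal coupling by $M_F$. For $F=0$ this is Vorobjev's linear model.

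The leaf of $M_F$ through $\xi\in\g^*$ is a quotient of $P$, and its symplectic form pulls back to
\[
q^*\omega_S+d\langle\xi+F(\xi),\vartheta\rangle .
\]
So $F$ measures how far the symplectic areas of spheres are from varying linearly.

\begin{corollary}\label{cor:poissonperiods}
Let $S$ be a symplectic leaf of compact type of $(M,\pi)$.
\begin{enumerate}[(i)]
\item There is a unique $F\in\mathcal F$ such that $(M,\pi)$ is isomorphic to $M_F$ near $S$, by a Poisson diffeomorphism that induces the identity on $A_S$.
\item $\pi$ is isomorphic to its linear model near $S$ if and only if $F=0$. If $A_S$ has a compact homotopy bundle, this is also equivalent to the integrability of $\pi$ near $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $(V,\pi_V,J)$ be the model of Theorem \ref{thm:poisson}. The differential $dJ(0)$ is dual to the surjection $j_0$. So $J$ is an embedding near $0$, and its image is an invariant submanifold tangent to $\g^*$. This image is the graph of some $F\in\mathcal F$. The equations $\pi_V^\sharp dJ_X=X_V$ determine $\pi_V$, so $J$ identifies the model with this graph. An isomorphism that intertwines the maps $J$ preserves their image, so $F$ is unique. This proves (i).

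For $s\in\ft$ we have $j(s)=d\langle F,s\rangle$. The period map of $T^*M_F$ is therefore $\varpi(\xi)s=d_\xi\langle F,s\rangle$, which vanishes if and only if $F=0$. Now (ii) follows from Corollary \ref{cor:periods}(iii).
\end{proof}

\begin{remark}
Suppose that the homotopy bundle $P_A$ is compact. If $H^2(P_A;\R)=0$, then $\ft=0$ by Lemma \ref{lem:compact}. So $\mathcal F=0$, and we obtain the theorem of \cite{CM}; when $S$ is a point, this is the theorem of \cite{Conn}. If instead $H^2(P_A;\R)\neq0$, with $S$ simply connected and $\g\neq0$, then $K$ is connected and acts trivially on $\ft$. The components of $F$ are then arbitrary invariant functions with vanishing $1$-jet, and $\mathcal F$ is infinite-dimensional. For such leaves the cohomological hypothesis of \cite{CM} is thus necessary, and Corollary \ref{cor:poissonperiods} lists all the germs that appear without it.
\end{remark}

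\begin{example}[A sphere with transverse type $\mathfrak{su}_2$]
Let $S=S^2$ and $A_S=TS^2\times\mathfrak{su}_2$. Then $P=S^3\times SU(2)$, $K=S^1\times SU(2)$ and $\ft=\R$. Every Poisson structure with these data along $S$ is isomorphic, near $S$, to the structure on $S^2\times\mathfrak{su}_2^*$ whose leaves are the products of the coadjoint orbits with
\[
\bigl(S^2,\ (1+g(|\xi|^2))\,\omega_S\bigr).
\]
Here $g$ is a germ of smooth function on $[0,\infty)$ with $g(0)=0$. It is a complete invariant, and the structure is integrable near $S$ only when $g=0$.
\end{example}

\end{document}
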